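# Phylogenies with the fewest errors: an approximation scheme for minimum quartet and triplet inconsistency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose an experiment reports an unrooted topology for every four of $n$ species, or a rooted topology for every three, and some reports are wrong. We show how to find a binary tree that contradicts at most $1+\varepsilon$ times the minimum possible number of reports. The algorithm is deterministic and runs in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$. The best previously known ratios were $O(n^2)$ for quartets and $n-2$ for triplets. The same algorithm gives a $(1+\varepsilon)$-approximation for the quartet or triplet median of a collection of trees, improving the factor 2. All these results follow from one theorem: for arbitrary bounded costs on quartets, local search finds a tree whose cost exceeds that of any other tree by at most $\varepsilon$ times their quartet distance.

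## 1. Introduction

Arunachaleswaran, De and Kannan [1] study the reconstruction of a tree from one unrepeatable noisy experiment on each triple of leaves. Their aim is to identify a broad class of noise models under which reconstruction is possible. They recover the tree exactly when errors are independent, their probabilities depend suitably on ultrametric distances, and no edge is too short.

We assume nothing about the errors. The natural goal is then to find the tree that contradicts the fewest experiments. This is a classical problem of phylogenetics, and it comes in three forms. Trees are binary and leaf-labelled unless stated otherwise.

* **Minimum Quartet Inconsistency (MQI).** Given one of the topologies $ab|cd$, $ac|bd$, $ad|bc$ for every four species, find an unrooted tree that violates the fewest.
* **Dense Rooted Triplet Inconsistency (Dense RTI).** Given one of $ab|c$, $ac|b$, $bc|a$ for every three species, find a rooted tree that violates the fewest.
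* **Quartet (or triplet) median.** Given trees on the same species, find a tree that minimizes the sum of its distances to them. The *distance* $d(T,U)$ is the number of 4-sets on which $T$ and $U$ differ, or the number of 3-sets for rooted trees. The quartet median is the objective of the species-tree method ASTRAL [20].

### Previous work

All these problems are NP-hard [4, 6, 17]. The table gives the best polynomial-time ratios known to us.

| Problem | Previous ratio | This paper |
|---|---|---|
| MQI | $O(n^2)$ (Jiang, Kearney and Li [13]) | $1+\varepsilon$ |
| Dense RTI | $n-2$ (see Byrka, Guillemot and Jansson [6]) | $1+\varepsilon$ |
| Quartet or triplet median | $2$ (Bansal, Dong and Fernández-Baca [3]) | $1+\varepsilon$ |

The approximability of MQI was posed as an open problem in 2000 [13], and no constant ratio was known.

Jiang, Kearney and Li [14] gave an approximation scheme for *maximizing* the number of satisfied quartets. Its additive error is $\varepsilon n^4$, so it approximates MQI only when a constant fraction of the input is wrong. At the other extreme, MQI is solvable in polynomial time when there are $O(n)$ errors [22]. There are also parameterized algorithms for quartets and triplets [11, 12], most recently Lin's $2^{O(k^{1/4})}+n^{O(1)}$ algorithm for $k$ quartet errors [19]. Arvanitakis, Chatziafratis, Luo and Makarychev [2] approximately recover a tree from $O(n)$ sampled quartets under random classification noise. For incomplete inputs, triplet inconsistency is hard to approximate within $2^{\log^{1-\varepsilon}n}$ [8].

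### Results

Write $T|_q$ for the tree that $T$ induces on a set $q$ of leaves.

**Theorem 1.** *Suppose every 4-set $q$ of species and every topology $\tau$ on $q$ has a rational cost $c_q(\tau)\in[0,1]$. Put $c(T)=\sum_q c_q(T|_q)$. For $0<\varepsilon\le1$, a deterministic algorithm finds a tree $T$ such that*
$$c(T)\le c(U)+\varepsilon\, d(T,U)\qquad\text{for every tree }U. \tag{1}$$
*Its running time is $2^{\mathrm{poly}(1/\varepsilon)}$ times a fixed polynomial in the input size. The same holds for rooted trees, with costs on 3-sets and the triplet distance.*

**Theorem 2.** *MQI, Dense RTI, the quartet median and the triplet median have deterministic $(1+\varepsilon)$-approximation algorithms with this running time.*

*Proof from Theorem 1.* For MQI and Dense RTI, let the reported topology cost 0 and the other two cost 1. For the median, let $c_q(\tau)$ be the fraction of input trees that do not display $\tau$.

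In each case $c_q(\tau)+c_q(\tau')\ge1$ for $\tau\ne\tau'$. Hence $d(T,U)\le c(T)+c(U)$. Applying (1) with $\varepsilon/3$ and an optimal $U$ gives
$$c(T)\le\frac{1+\varepsilon/3}{1-\varepsilon/3}\,c(U)\le(1+\varepsilon)\,c(U).\qquad\square$$

Section 8 applies Theorem 1 to random noise combined with adversarial corruption. It also shows that Theorem 2 cannot be extended to non-binary trees unless P = NP.

### Method and credit

The algorithm is a local search with two kinds of steps. It either moves one leaf, or rebuilds a connected piece of the tree using an additive approximation algorithm.

To compare a locally optimal tree $T$ with another tree $U$, we argue recursively. If the two trees are far apart, the additive guarantee suffices. If they are close, we move a few leaves of $U$ so that it shares a balanced three-way split with $T$. Up to a lower-order error, this changes the cost of $U$ by minus the total effect of certain single-leaf moves in $T$. Local optimality controls those moves. We then recurse on the three parts, and a concave potential prevents the errors from accumulating.

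Combining single-element moves, additive approximation and divide and conquer is the idea of Kenyon-Mathieu and Schudy [16] for rankings; see also [15]. Rankings have a common set of positions, whereas two different trees do not. Our main new step is the alignment lemma (Lemma 7), which matches positions in two trees through a random sample.

The decomposition of costs at a vertex follows Bryant and Steel [5]. A symmetry argument like that of Lemma 4 is used by Lin [18]. The additive algorithm adapts the skeleton idea of [14] and the low-rank method of [9, 10].

## 2. Instances, pieces and stable trees

Until Section 7, trees are unrooted. A *quartet* is a 4-set of leaves, and $R+y$ means $R\cup\{y\}$. To *move* a leaf $x$ is to delete it and reattach it to some edge. This does not change the restriction of the tree to any set that avoids $x$. The notation $O(\cdot)$, $\Omega(\cdot)$ hides absolute constants only.

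We use one standard fact [21]: for any fixed leaf $a$, a tree is determined by its topologies on the quartets containing $a$.

### Instances

An *instance* $P$ has a leaf set $L=S\sqcup A$ with $|L|\ge4$.

* $S$ consists of $m$ *free leaves*, each of weight 1.
* $A$ consists of $t\le2$ *terminals*, each with a positive integer weight $w(a)\ge m/7$.
* Each quartet $q$ has weight $w(q)=\prod_{y\in q}w(y)$ and costs $c_q(\tau)\in[0,w(q)]$.

For trees $T,U$ on $L$, define
$$c(T)=\sum_q c_q(T|_q),\qquad d(T,U)=\sum_{q:\,T|_q\ne U|_q}w(q),\qquad \Phi=\sum_q w(q).$$
The unrooted setting of Theorem 1 is the case $t=0$.

A quartet is *full* if it contains $A$. Full quartets have weight $W=\prod_{a\in A}w(a)$. Put $N=Wm^{4-t}$. A quartet with $j$ free leaves omits $t-4+j$ terminals, so
$$w(q)\le 49N/m^j,\qquad\text{and}\qquad N/256\le\Phi\le196N. \tag{2}$$
The upper bound on $\Phi$ follows by summing over the at most four possibilities for $q\cap A$. The lower bound follows from $\Phi\ge W\binom m{4-t}$.

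### Pieces

A *clade* of $T$ is the set of leaves on one side of an edge. Choose at most two disjoint clades whose union contains $A$. Contract each to a terminal whose weight is the sum of the weights of its leaves.

A quartet on the new leaf set stands for all the quartets obtained by replacing each of its terminals with a member of the corresponding clade. Define its costs by summing over those quartets.

If the result $P'$ is an instance, meaning that it has at least four leaves and satisfies the weight condition, we call it a *piece* of $(P,T)$. We write $T'$ for the contracted tree, and $c'$ and $\Phi'$ for the cost and total weight in $P'$. The instance $P$ is itself a piece, a piece of a piece is a piece, and there are $O(|L|^2)$ pieces.

Given a tree $V$ on the leaves of $P'$, let $T[V]$ be obtained by replacing its terminals with the corresponding rooted subtrees of $T$. A quartet with at least two leaves in one contracted clade has the same topology in $T$ and $T[V]$. Therefore
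$$c(T)-c(T[V])=c'(T')-c'(V). \tag{3}$$

### Tripartitions

An internal vertex of $T$ splits $L$ into three *branches* $Y_1,Y_2,Y_3$. Suppose each branch contains at most one terminal. For each $i$ with $|Y_i|\ge3$, the *child* $P_i$ is obtained by contracting $L\setminus Y_i$ and keeping any terminal in $Y_i$. Its total weight $\Phi_i$ is the weight of the quartets with at least three leaves in $Y_i$.

Every other quartet has exactly two leaves in some branch, so the tripartition determines its topology. Consequently, if a tree $U'$ has the same tripartition, then
$$c(T)-c(U')=\sum_i\big(c_i(T_i)-c_i(U'_i)\big),\qquad d(T,U')=\sum_i d_i(T_i,U'_i), \tag{4}$$
where the subscript $i$ refers to $P_i$ and to the contracted trees.

### Stability

Call $T$ *$\gamma$-stable* for $P$ if the following hold for every piece $P'$ and every tree $V$ on the leaves of $P'$.

* **(S1)** $c'(T')-c'(V)\le\gamma\Phi'$.
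* **(S2)** $c'(T')-c'(V)\le\gamma$ if $V$ arises from $T'$ by moving one free leaf, or if $P'$ has fewer than 35 free leaves.

Stability is inherited by pieces. Sections 3–5 prove the following statement.

**Theorem 3.** *There is an absolute constant $c_0>0$ with the following property. If $0<\varepsilon\le1$ and $\gamma\le c_0\varepsilon^{21}$, then in every instance every $\gamma$-stable tree $T$ satisfies (1).*

## 3. Three sampling lemmas

Let $p_1,p_2,\dots$ be independent uniform free leaves, and put $R_k=A\cup\{p_1,\dots,p_k\}$.

Let $A\subseteq R\subseteq L$ with $|R|\ge2$. Each leaf $y\notin R$ *attaches* to an edge of $T|_R$, namely the edge that is subdivided to form $T|_{R+y}$. The leaves attaching to one edge form a *cell* of $(T,R)$. If $|R|=1$, we regard $L\setminus R$ as a single cell. A quartet is *scattered* in $(T,R)$ if no cell contains two of its leaves.

**Lemma 4 (small cells).** *Let $k\ge1$, and let $\kappa m$ be the size of the largest cell of $(T,R_k)$. Then $\mathbb E[\kappa^2]\le5/(k+1)$.*

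*Proof.* Draw two more independent uniform free leaves $x,y$. They lie in a common cell with probability at least $\mathbb E[\kappa^2]$.

Now condition on $x$ and on the multiset $\{p_1,\dots,p_k,y\}$. This fixes the tree $K=T|_{R_k\cup\{x,y\}}$, and $y$ is a uniformly random one of the $k+1$ entries. If $x$ and $y$ lie in a common cell, then $y$ occurs only once in the multiset and is within three edges of $x$ in $K$. At most five leaves of $K$, including $x$, are that close to $x$. So the probability is at most $5/(k+1)$. $\square$

When both terminals are very heavy, the quartets that are not full carry almost no weight, and we will need to ignore them. We therefore fix a family of *relevant* quartets. It consists either of all quartets, or, when $t=2$, of the full quartets only. Write $V\sim_ZV'$ if the trees $V$ and $V'$ agree on every relevant quartet contained in $Z$.

**Lemma 5 (transfer).** *Let $A\subseteq R$, $|R|\ge3$ and $V\sim_RV'$.*

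*(a) Any leaf $x\notin R$ can be moved in $V'$ so that the resulting tree $V''$ satisfies $V''\sim_{R+x}V$.*

*(b) Let $q$ be relevant and scattered in $(V,R)$. If $V\sim_{R+y}V'$ for every $y\in q$, then $V|_q=V'|_q$.*

*Proof.* First suppose all quartets are relevant, so that $V\sim_ZV'$ means $V|_Z=V'|_Z$.

For (a), take the edge of $V|_R=V'|_R$ to which $x$ attaches in $V$. Reattach $x$ in $V'$ anywhere on the path representing that edge.

For (b), the leaves of $q\setminus R$ attach to distinct edges of $V|_R$, and they attach to the same edges in both trees. This determines the restriction to $R\cup q$.

Now suppose $A=\{a,b\}$ and only full quartets are relevant. Order the free leaves by the point at which they branch off the path from $a$ to $b$, allowing ties. The topologies $ax|yb$, $ay|xb$ and $ab|xy$ say respectively that $x$ precedes $y$, follows $y$, or is tied with $y$. So for $Z\supseteq A$, the relation $V\sim_ZV'$ says that the two orders agree on $Z\setminus A$. The branching points of $R\setminus A$ cut the path into open gaps.

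For (a), if $x$ is tied in $V$ with some $r\in R\setminus A$, attach it to the pendant edge of $r$. Otherwise attach it to the path, inside the corresponding gap.

For (b), let $q=\{a,b,x,y\}$. The comparisons of $x$ and $y$ with $R\setminus A$ determine their comparison with each other, unless both branch off inside the same open gap. In that case they lie in the same cell, which is excluded. $\square$

**Lemma 6 (balanced tripartition).** *There is an absolute constant $\lambda\in(0,1)$ such that the following holds for every tree $T$ when $m\ge35$. With probability at least $7^{-3}$, the set $\Pi=R_{3-t}$ has three elements, all children at the median vertex of $\Pi$ in $T$ are pieces, and $\sum_i\Phi_i\le\lambda\Phi$.*

*Proof.* Draw $T$ in the plane so that the terminals are consecutive in the cyclic order of the leaves. For two terminals, do this by drawing all subtrees on one side of the path between them.

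Starting after the terminals, cut the free leaves into six consecutive blocks $I_1,\dots,I_6$, each of size at least $\lfloor m/6\rfloor\ge m/7$. With probability at least $7^{-3}$, we have $p_j\in I_{2j}$ for all $j\le3-t$. Assume this happens.

The three members of $\Pi$ cut the cyclic order into three open arcs. Each arc contains a whole block, except for the empty arc between two terminals. Each branch at the median is a cyclic interval containing exactly one member of $\Pi$, so it misses the arc between the other two. Hence
$$\text{the complement of each branch contains two terminals or at least }m/7\text{ free leaves.} \tag{5}$$
Thus each child has at most two terminals, all of weight at least $m/7$, and is a piece.

Let $Y$ be a branch with at least $m/3$ free leaves. A full quartet with exactly two leaves in $Y$ is formed by choosing $2-|A\cap Y|$ free leaves inside $Y$ and $2-|A\setminus Y|$ outside. If the second number is positive, (5) provides at least $m/7\ge5$ free leaves outside.

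There are therefore $\Omega(m^{4-t})$ such quartets, of total weight $\Omega(N)=\Omega(\Phi)$. None has three leaves in a branch, so none contributes to $\sum_i\Phi_i$. $\square$

## 4. The alignment lemma

**Lemma 7.** *There are absolute constants $C\ge1$ and $\rho_0\in(0,1)$ with the following property. Let $T,U$ be trees for an instance with $m\ge35$. Put*
$$D=d(T,U),\qquad\rho=D/\Phi,\qquad\eta=\rho^{1/20},$$
*and suppose $0<\rho\le\rho_0$. Then there are a tree $U'$, a set $M\subseteq S$, and for each $x\in M$ a tree $T^x$ obtained from $T$ by moving $x$, such that:*

1. *$T$ and $U'$ share a tripartition whose children are pieces and satisfy $\sum_i\Phi_i\le\lambda\Phi$;*
2. *$|M|\le C\eta D$ and $d(T,U')\le(1+C\eta)D$;*
3. $c(U')-c(U)\le\sum_{x\in M}\big(c(T)-c(T^x)\big)+C\eta D$.

*Proof.*

**Step 1: the relevant quartets.** If $t=2$ and both terminals have weight greater than $m/\sqrt\rho$, declare only the full quartets relevant. Otherwise declare all quartets relevant. An irrelevant quartet with $j$ free leaves omits a heavy terminal, so
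$$w(q)\le\sqrt\rho\,N/m^j. \tag{6}$$

We claim that for every $\ell\ge1$,
$$\Pr[T\not\sim_{R_\ell}U]=O(\ell^4\sqrt\rho). \tag{7}$$
A fixed set of $j$ free leaves lies in $R_\ell$ with probability at most $(\ell/m)^j$. By (2), the number of full quartets on which $T$ and $U$ differ is at most
$$D/W\le196\,\rho\,m^{4-t}. \tag{8}$$
So $R_\ell$ contains such a quartet with probability $O(\ell^4\rho)$.

This proves (7) when all relevant quartets are full. It also proves (7) when $t=1$, because the quartets containing a fixed leaf determine a tree.

In the remaining case, $A=\{a,b\}$ with, say, $w(b)\le m/\sqrt\rho$. By the same fact, it suffices to consider in addition the quartets containing $a$ but not $b$. The trees differ on at most
$$D/w(a)\le196\,\rho\,w(b)\,m^2\le196\sqrt\rho\,m^3$$
of these. This proves (7).

**Step 2: a good sample.** Let $k=\lceil\rho^{-1/10}\rceil$, which is at least 3 when $\rho_0$ is small. Put $R=R_k$ and $\Pi=R_{3-t}\subseteq R$. Define
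$$M=\{x\in S\setminus\Pi:\ T|_{\Pi+x}\ne U|_{\Pi+x}\},\qquad B=\{y\in S:\ T\not\sim_{R+y}U\}.$$
The set $M$ is empty if $|\Pi|<3$. Otherwise each $\Pi+x$ is a full quartet. In both cases $M\subseteq B$.

By (8), $\mathbb E|M|=O(\rho m)$. By (7) with $\ell=k+1$, $\mathbb E|B|=O(\rho^{1/10}m)=O(\eta m)$. By Lemma 4, $\mathbb E[\kappa^2]\le5\eta^2$ for both $T$ and $U$.

By Markov's inequality, with large enough absolute constants, each of the following four statements fails with probability at most $7^{-4}$:

* $|M|=O(\rho m)$;
* $|B|=O(\eta m)$;
* every cell of $(T,R)$ has size $O(\eta m)$;
* every cell of $(U,R)$ has size $O(\eta m)$.

Since $4\cdot7^{-4}<7^{-3}$, we can fix a sample for which all four hold, together with the conclusion of Lemma 6 for $T$.

For small $\rho_0$ we have $B\ne S$, and hence $T\sim_RU$. In particular, $B$ and $M$ are disjoint from $R$.

**Step 3: the moves.** Starting from $U$, move the leaves $x\in M$ one at a time, using Lemma 5(a) to obtain agreement with $T$ on $R+x$. Moving one of these leaves does not affect the restriction to $R+y$ for any other leaf $y$. The resulting tree $U'$ therefore satisfies
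$$U'\sim_{R+y}T\qquad\text{for all }y\in M\cup(L\setminus B). \tag{9}$$

Separately for each $x\in M$, use Lemma 5(a) to move $x$ in $T$ so as to obtain agreement with $U$ on $R+x$. The resulting tree $T^x$ satisfies
$$T^x\sim_{R+y}U\qquad\text{for all }y\in\{x\}\cup(L\setminus B). \tag{10}$$

For every $y\notin\Pi$ we have $U'|_{\Pi+y}=T|_{\Pi+y}$. For $y\in M$ this follows from (9). For $y\notin M$, both sides equal $U|_{\Pi+y}$. The topology on $\Pi+y$ specifies which branch at the median of $\Pi$ contains $y$. So $T$ and $U'$ have the same tripartition there, which proves (1) of the lemma.

**Step 4: the accounting.** For $x\in M$, let $\mathcal G_x$ be the set of quartets $q\ni x$ such that

* $q$ is relevant,
* $q\cap B=\{x\}$, and
* $q$ is scattered in both $(T,R)$ and $(U,R)$.

The sets $\mathcal G_x$ are pairwise disjoint. By (9), (10) and Lemma 5(b),
$$U'|_q=T|_q\quad\text{and}\quad T^x|_q=U|_q\qquad\text{for all }q\in\mathcal G_x. \tag{11}$$

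Let $E_x$ be the total weight of the quartets that contain $x$ and are not in $\mathcal G_x$. Consider the quartets that contain $x$ and have $j$ free leaves. Only $O(\eta m^{j-1})$ of them contain a second leaf of $B$ or two leaves of one cell. Each has weight $O(N/m^j)$ by (2). The irrelevant quartets containing $x$ have total weight $O(\sqrt\rho\,N/m)$ by (6). Hence $E_x=O(\eta N/m)$, and
$$E:=\sum_{x\in M}E_x=O(\rho m\cdot\eta N/m)=O(\eta D).$$

Put $g_x=\sum_{q\in\mathcal G_x}\big(c_q(T|_q)-c_q(U|_q)\big)$. The trees $U$ and $U'$ agree on quartets avoiding $M$, and $T$ and $T^x$ agree on quartets avoiding $x$. So (11) gives
$$c(U')-c(U)\le\sum_{x\in M}g_x+E,\qquad g_x\le c(T)-c(T^x)+E_x,\qquad d(T,U')\le D+E.$$
This proves part 3 and the second bound in part 2.

Finally, $D\ge1$ implies $\eta\ge\sqrt\rho\ge\Phi^{-1/2}$. Thus $\eta\Phi\ge\sqrt\Phi\ge\binom m4^{1/2}\ge m$, and so $|M|=O(\rho m)=O(\eta D)$. $\square$

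## 5. Proof of Theorem 3

With $C,\rho_0,\lambda$ as above, put
$$\sigma=\lambda^{-1/20}>1,\qquad\Lambda=\frac{2^{21}C}{\varepsilon(\sigma-1)},\qquad\delta=\min\{\rho_0,(\sigma\Lambda)^{-20}\}.$$
Define
$$h(\rho)=\frac{\varepsilon\rho}{(1+\Lambda\rho^{1/20})^{20}},\qquad H(D,\Phi)=\Phi\,h(D/\Phi)=\frac{\varepsilon D}{\big(1+\Lambda(D/\Phi)^{1/20}\big)^{20}}.$$
The derivative $h'(\rho)=\varepsilon(1+\Lambda\rho^{1/20})^{-21}$ is positive and decreasing, so $h$ is increasing and concave. Hence $H$ is nondecreasing in both arguments, and Jensen's inequality gives
$$\sum_iH(D_i,\Phi_i)\le H\Big(\sum_iD_i,\ \sum_i\Phi_i\Big).$$
Also $H(D,\Phi)\le\varepsilon D$, and $H(sD,\Phi)\le sH(D,\Phi)$ for $s\ge1$.

We have $h(\delta)\ge2^{-20}\varepsilon\delta=\Omega(\varepsilon^{21})$. So we can choose $c_0$ to ensure that $\gamma\le h(\delta)\le1$.

We prove by induction on the integer $\Phi$ that, in every instance, every $\gamma$-stable $T$ and every $U$ satisfy
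$$c(T)-c(U)\le H(D,\Phi),\qquad\text{where }D=d(T,U). \tag{12}$$
This implies the theorem. It is trivial when $D=0$, so let $D\ge1$ and $\rho=D/\Phi$.

**Case $\rho\ge\delta$.** By (S1), $c(T)-c(U)\le h(\delta)\Phi\le H(D,\Phi)$.

**Case $m<35$.** By (S2), $c(T)-c(U)\le h(\delta)\le h(1)=H(1,1)\le H(D,\Phi)$.

**Case $\rho<\delta$ and $m\ge35$.** Apply Lemma 7. The children are pieces of smaller total weight, and their contracted trees $T_i$ are $\gamma$-stable. By (4), the induction hypothesis and the properties of $H$,
$$c(T)-c(U')\le H\big((1+C\eta)D,\lambda\Phi\big)\le H(D,\lambda\Phi)+C\eta D.$$
By (S2), $c(T)-c(T^x)\le\gamma\le1$ for each $x\in M$. Parts 2 and 3 of Lemma 7 then give $c(U')-c(U)\le2C\eta D$. Adding the two bounds,
$$c(T)-c(U)\le H(D,\lambda\Phi)+3C\eta D.$$
Since $\rho<\delta$, we have $\sigma\Lambda\eta\le1$. The mean value theorem gives
$$\begin{aligned}H(D,\Phi)-H(D,\lambda\Phi)&=\varepsilon D\big[(1+\Lambda\eta)^{-20}-(1+\sigma\Lambda\eta)^{-20}\big]\\&\ge\varepsilon D\cdot20\cdot2^{-21}(\sigma-1)\Lambda\eta\\&=20\,C\eta D.\end{aligned}$$
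This proves (12). $\square$

## 6. An additive approximation with terminals

**Lemma 8.** *Given an instance and a rational $\beta\in(0,1/2)$, a tree of cost at most $\min_Uc(U)+O(\beta\Phi)$ can be found deterministically in time $2^{\mathrm{poly}(1/\beta)}$ times a fixed polynomial in the input size.*

*Proof.* If $m<1/\beta$, try all trees. Assume from now on that $m\ge1/\beta$.

**Reduction to an assignment problem.** Let $k=\lceil5/\beta^2\rceil$. A *skeleton* is a tree $K$ with between 2 and $k+2$ leaves. Of these, $t$ are labelled by the terminals and the rest are dummies. There are $k^{O(k)}$ skeletons, and we try them all.

Fix a linear order on $S$ and an orientation of each edge of $K$. An assignment $\phi:S\to E(K)$ defines a tree $V_\phi$ as follows. Attach each $x\in S$ to its own new vertex on the edge $\phi(x)$, following the fixed order along each edge. Then restrict to $L$. The topology $V_\phi|_q$ depends only on $q$ and the values of $\phi$ on $q\cap S$.

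Let $U$ be optimal. By Lemma 4, there is $R\supseteq A$ with $|R|\le k+2$ such that all cells of $(U,R)$ have size at most $\beta m$. This forces $|R|\ge2$.

Take $K=U|_R$, with its free leaves replaced by dummies. Assign each leaf outside $R$ to the edge where it attaches, and assign each free leaf in $R$ to its own pendant edge. Each edge receives at most $\beta m+2\le3\beta m$ leaves.

A quartet whose free leaves are assigned to distinct edges has the same topology in $V_\phi$ and $U$. By (2), the other quartets have total weight $O(\beta\Phi)$. It therefore suffices to minimize $c(V_\phi)$ within $O(\beta\Phi)$ for each fixed skeleton.

**A quartic form.** Put $J=|E(K)|$ and $\nu=mJ$. Let $\mathcal Z\subset\mathbb R^\nu$ be the polytope
$$z_{x,e}\ge0,\qquad\sum_ez_{x,e}=1\quad(x\in S).$$
Let $g(z)$ be the expectation of $c(V_\phi)$ when each $x$ independently chooses the edge $e$ with probability $z_{x,e}$. Given $z$, the method of conditional expectations finds $\phi$ with $c(V_\phi)\le g(z)$. So it suffices to minimize $g$ approximately.

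A quartet with $j$ free leaves contributes monomials of degree $j$ to $g$, with coefficients at most $49N/m^j$. Multiply these by $(m^{-1}\sum_{x,e}z_{x,e})^{4-j}$, which equals 1 on $\mathcal Z$. Summing over the at most four possibilities for $q\cap A$ and symmetrizing, we obtain
$$g(z)=196\,Nm^{-4}\,F(z,z,z,z)\qquad(z\in\mathcal Z),$$
where $F$ is a symmetric 4-linear form with coefficients in $[0,1]$. We must minimize $F(z,z,z,z)$ within $O(\beta m^4)$.

**A low-rank approximation.** Write $F$ as a $\nu\times\nu^3$ matrix $G$. Its Frobenius norm satisfies $\|G\|_F\le\nu^2$. Put $\theta=\beta/J^2$.

We build orthogonal vectors $u_1,\dots,u_r$. Let $Q$ be the orthogonal projection onto the span of those chosen so far, and let $G'=(I-Q)G$. While some column $u$ of $G'$ satisfies
$$\|G'^{\top}u\|^2>\theta^4\nu^4\|u\|^2,$$
append $u$ to the list. Each step lowers $\|G'\|_F^2$ by more than $\theta^4\nu^4$, so $r\le\theta^{-4}$. At termination, summing over the columns gives
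$$\|G'\|_{\rm op}^4\le\|G'^\top G'\|_F^2\le\theta^4\nu^4\|G'\|_F^2\le\theta^4\nu^8.$$
The $u_i$ are Gram–Schmidt vectors of columns of $G$, so they are rational and have polynomial bit length. Rescale them by rationals so that their norms lie in $[1,2]$.

**Enumeration.** Let $s=\lceil\sqrt m\,\rceil$. Every $z\in\mathcal Z$ has $\|z\|\le s$, so the vector $(\langle u_i,z\rangle)_{i\le r}$ lies in $[-2s,2s]^r$. Cover this set by $2^{\mathrm{poly}(1/\beta)}$ cubes of side $\theta s/(r+1)$. For each cube, use linear programming to find a point of $\mathcal Z$ that maps into it, if there is one.

If $z$ and $z'$ map into the same cube, then $\|Q(z-z')\|\le\theta s$. Hence
$$\|G^\top(z-z')\|\le\|G\|_F\,\theta s+\|G'\|_{\rm op}\cdot2s\le3\theta\nu^2s=3\beta m^2s.$$
Changing the four arguments one at a time and using symmetry,
$$|F(z,z,z,z)-F(z',z',z',z')|\le4\cdot3\beta m^2s\cdot s^3=O(\beta m^4).$$
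The best of the points found is therefore accurate enough. $\square$

## 7. The algorithm and the proof of Theorem 1

Given an instance, choose a rational $\gamma=\Theta(\varepsilon^{21})$ as in Theorem 3. Start with any tree $T$ and repeat the following.

1. For every piece $P'$ of $(P,T)$, generate these candidates $V$:
   * all trees obtained from $T'$ by moving one free leaf;
   * all trees on the leaves of $P'$, if it has fewer than 35 free leaves;
   * one tree whose cost is within $\gamma\Phi'/2$ of the optimum of $P'$, by Lemma 8.
2. If some candidate has $c'(T')-c'(V)>\gamma/2$, replace $T$ by $T[V]$. Otherwise output $T$.

By (3), each replacement lowers $c(T)\in[0,\Phi]$ by more than $\gamma/2$. So there are at most $2\Phi/\gamma$ replacements.

At termination (S2) holds. Moreover, since $\Phi'\ge1$, every piece satisfies
$$c'(T')\le\min_Vc'(V)+\gamma\Phi'/2+\gamma/2\le\min_Vc'(V)+\gamma\Phi'.$$
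This is (S1). The output is thus $\gamma$-stable, and Theorem 3 gives (1).

**Unrooted trees.** Use the instance with no terminals. Then $\Phi=\binom n4$, which gives the stated running time.

**Rooted trees.** Add one terminal $a$ of weight $n$, attached at the root. This identifies rooted trees with unrooted trees on $n+1$ leaves, and identifies $xy|z$ with $xy|za$. Give $xy|za$ a cost equal to $n$ times that of $xy|z$. Give cost 0 to all quartets avoiding $a$. Then $\Phi=O(n^4)$.

Let $d_3$ be the triplet distance between two rooted trees. If they differ on a quartet avoiding $a$, they differ on a triple inside it. So their distance in this instance is at most $nd_3+nd_3$. Run the algorithm with $\varepsilon/2$ and divide (1) by $n$. $\square$

## 8. Noisy experiments, and limits

### Random noise with adversarial corruption

Suppose a rooted tree $T^*$ generates one independent answer for each triple $s$. Assume that the true topology is more likely than each false one by at least $\mu_s\ge0$. The distributions are unknown and may differ between triples. This includes the distance-based models of [1], with no condition on edge lengths. An adversary then sees all the answers and changes $f$ of them.

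**Corollary 9.** *Apply Theorem 1 with cost 0 for each reported topology and cost 1 otherwise. With probability at least $1-n^{-n}$, the output $T$ satisfies*
$$\sum_{s:\,T|_s\ne T^*|_s}(\mu_s-2\varepsilon)\le2f+\frac{n\ln n}{\varepsilon}.$$
*In particular, if every $\mu_s\ge\mu>0$ and $\varepsilon=\mu/4$, then $d(T,T^*)\le4f/\mu+8n\ln n/\mu^2$.*

*Proof.* Let $c^0$ be the cost before corruption. Fix a tree $V\ne T^*$, and let $\Delta$ be the set of triples on which they differ. Then $c^0(V)-c^0(T^*)$ is a sum of $|\Delta|$ independent variables in $[-1,1]$, with mean at least $\sum_{s\in\Delta}\mu_s$.

Put $u=\varepsilon|\Delta|+n\ln n/\varepsilon$. By Hoeffding's inequality, the sum falls more than $u$ below its mean with probability at most $e^{-u^2/(2|\Delta|)}\le n^{-2n}$. There are $(2n-3)!!\le n^n$ rooted trees. So with probability at least $1-n^{-n}$, this happens for none of them.

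For $V=T$, inequality (1) gives $c^0(T)-c^0(T^*)\le\varepsilon|\Delta|+2f$. Combining the two bounds proves the claim. $\square$

This complements the theorem of [1], which gives exact recovery with margins tending to zero but allows no adversary.

### Limits

The problems in Theorem 2 are NP-hard and have polynomially bounded integer objectives. So the dependence on $1/\varepsilon$ cannot be made polynomial unless P = NP. We have not tried to optimize it, and the bound proved here is far from practical.

The restriction to binary trees is also necessary.

**Proposition 10.** *Suppose Dense RTI is extended so that a triple may be reported as unresolved and the output tree may be non-binary. The resulting problem has no polynomial-time approximation scheme unless P = NP.*

*Proof.* Correlation clustering asks for a partition of the vertices of a graph that minimizes the number of *disagreements*: edges between parts, plus non-edges within parts. It is APX-hard [7].

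Given a graph on $n$ vertices, add a set $Z$ of $n^4$ new leaves. Report $xy|z$ whenever $xy$ is an edge and $z\in Z$. Report every other triple as unresolved.

A partition with $k$ disagreements gives a tree of cost at most $n^4k+n^3$. Join to the root every leaf of $Z$ and one star, or single leaf, for each part.

Conversely, take any tree and any $z\in Z$. The relation "$x=y$ or the tree displays $xy|z$" is an equivalence relation on the vertices of the graph. Each disagreement $xy$ of this partition gives a violated triple $\{x,y,z\}$. So a tree of cost $c$ yields, for the best $z$, a partition with at most $c/n^4$ disagreements.

An approximation scheme for the tree problem would therefore give one for correlation clustering. $\square$
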